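# Vortex sheets of arbitrary sign with non-increasing energy, and Delort's theorem for a free rigid body

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every vortex-sheet datum for the two-dimensional Euler equations, with no sign condition, has a global weak solution whose energy is non-increasing and whose vorticity remains a bounded measure. This holds in the plane and in smooth bounded or exterior domains, with test fields that need not vanish on the wall. For a rigid body moving freely in the fluid, we prove global existence for every compactly supported measure vorticity. The energy inequality holds when that measure has a sign. No symmetry is assumed.

## 1. Introduction

A vortex-sheet datum is a velocity of locally finite energy whose vorticity is a finite measure. The problem of DiPerna and Majda [DM] is to solve the Euler equations for such data. Smooth approximations satisfy two bounds: the energy does not increase, and the vorticity is bounded as a measure. One wants a solution that keeps both. The best previous results are as follows.

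- Delort [D] proved existence when the singular part of the vorticity has a sign.
- Li [Li] recently removed the sign condition in the whole plane, using the convex integration of Bruè, Colombo and Kumar [BCK]. That theorem contains no energy inequality.
- Demmel and Wiedemann [DW] constructed, for every $L^2$ datum on the torus, a solution whose energy never exceeds its initial value. Their construction does not control vorticity. They leave open domains with boundary and monotonicity of the energy.
- The force on a wall is defined only for *boundary-coupled* solutions, whose test fields may be nonzero on the wall [ILLS]. These were known to exist for integrable vorticity [ILLS] and under mirror symmetry [LNX].
- For a free rigid body, Glass and Sueur [GS1] treated compactly supported $L^p$ vorticity, $p>1$. Sueur [S] treated vortex sheets around a disk, with the energy inequality, for mirror-symmetric data with one sign on each side of the axis.

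### Setting

Let $\Omega$ be the plane, a smooth bounded domain, or a smooth exterior domain. We consider two cases.

**(W)** The boundary is a fixed wall.

**(B)** $\Omega=\mathbb R^2\setminus S$, where $S$ is a smooth, compact, connected and simply connected body of mass $m>0$ and moment of inertia $J>0$. We use the body frame, as in [GS1].

A *field* is a divergence-free $u\in L^2_{loc}(\mathbb R^2)$ that vanishes outside $\Omega$ in case (W), and equals a rigid motion $\ell_u+r_ux^\perp$ on $S$ in case (B). Put $q_u=(\ell_u,r_u)$, with $q_u=0$ in case (W). The square-integrable fields form a Hilbert space $\mathcal H$, with norm $\|\cdot\|$ and product
$$(u,v)=\int_\Omega u\cdot v+m\,\ell_u\cdot\ell_v+Jr_ur_v .$$
Vorticity is always taken in $\Omega$, and $\|\cdot\|_{\mathcal M}$ is its total variation there.

Let $\chi_R=\chi(\cdot/R)$ be a radial cutoff, equal to $1$ on the disk $B_R$ and supported in $B_{2R}$. To allow circulation at infinity, fix $\beta\in\mathbb R$ and set
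$$V=\beta(1-\chi_{R_V})\frac{x^\perp}{|x|^2},\qquad V_R=\chi_RV,\qquad \mathcal X=V+\mathcal H,$$
where $R_V\ge2$ and $\partial\Omega\subset B_{R_V/2}$. If $\Omega$ is bounded, take $\beta=0$.

Let $D\Psi$ be the symmetric part of $\nabla\Psi$, and let $[\Psi]=\|D\Psi\|_{L^\infty(\Omega)}$, using the operator norm on matrices. The *test fields* $\mathcal T$ are the fields with bounded support and $[\Psi]<\infty$. For $q=(\ell,r)$ define
$$L_q\Psi=(\ell+rx^\perp)\cdot\nabla\Psi-r\Psi^\perp=-\nabla^\perp\big((\ell+rx^\perp)\cdot\Psi^\perp\big),\tag{1}$$
$$b(q;u,\Psi)=-\int_\Omega u\cdot L_q\Psi-mr\,\ell_u^\perp\cdot\ell_\Psi,\qquad \mathcal B(u,\Psi)=\int_\Omega u\otimes u:D\Psi+b(q_u;u,\Psi).$$
A *weak solution* with datum $v_0$ is a weakly continuous path in $\mathcal X$ with $v(0)=v_0$ and
$$(v(t)-v(s),\Psi)=\int_s^t\mathcal B(v,\Psi)\qquad\text{for all }\Psi\in\mathcal T,\ s\le t .$$
The version with time-dependent $C^1$ test fields follows by the product rule. In case (W) such a solution is boundary-coupled. In case (B) this is the formulation of [GS1], including the term $-mr\ell^\perp\cdot\ell_\Psi$ from Newton's law in the rotating frame.

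The (doubled, renormalized) energy is
$$\mathcal E(u)=\|u-V\|^2+2\lambda(u),\qquad \lambda(u)=\lim_{R\to\infty}(u-v_0,V_R).$$
The limit exists along every weak solution, by Lemma 2(i) below. If $\beta=0$, then $\mathcal E(u)=\|u\|^2$. In general, $\mathcal E(u)-\mathcal E(u')$ is the limit of the difference of the energies cut off by $\chi_R$, so energy differences do not depend on $v_0$.

### Results

**Theorem 1.** *In case (W), let $v_0\in\mathcal X$ have $M=\|\operatorname{curl}v_0\|_{\mathcal M}<\infty$, and let $\varepsilon>0$. There is a weak solution on $[0,\infty)$, right-continuous in $L^2$, such that*
$$\mathcal E(v(t))\le\mathcal E(v(s))\quad\text{for all }0\le s\le t,\qquad \sup_t\|\operatorname{curl}v(t)\|_{\mathcal M}\le M+\varepsilon .$$
*If $\beta=0$, this also holds with $M=\infty$, that is, for every $v_0\in\mathcal H$.*

The last sentence answers, for planar domains, the two questions of [DW] mentioned above.

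**Theorem 2.** *In case (B), let the vorticity of $v_0\in\mathcal X$ be a measure with bounded support and total variation $M<\infty$. Let $\varepsilon>0$.*

*(a) There is a weak solution on $[0,\infty)$ with $\|\operatorname{curl}v(t)\|_{\mathcal M}\le 3M+\varepsilon$ and $\mathcal E(v(t))\le\mathcal E(v_0)+\varepsilon$ for all $t$.*

*(b) If $\operatorname{curl}v_0$ has a sign, the solution can be chosen with $\mathcal E(v(t))\le\mathcal E(v_0)$ for all $t$.*

For the free body with vorticity of both signs, we do not remove the $\varepsilon$ from the energy bound. We also do not claim that the solutions are viscosity limits, that they transport vorticity or preserve its sign, or that they satisfy Kelvin's theorem.

### Method

Limits of smooth solutions satisfy the equations up to a stress, and the stress is bounded by the energy $e$ missing from the limit. To remove the stress without creating energy, one needs a margin between the two. Smaller margins cost more vorticity.

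In Section 3 we show that a relative margin $\eta$ costs vorticity at most $C\eta^{-3}\sqrt e$. In Section 4 we obtain $\eta\gtrsim e^{1/12}$ by restarting and averaging the solutions that lose energy *fastest*. Restarting, averaging and time-dependent mollification appear in [DW]; the extremal choice is what makes the margin quantitative. A duality argument replaces spatial mollification, which is the obstacle at the boundary in [DW]. Section 5 handles averages of solutions with different body trajectories.

## 2. Preliminaries

We use three classical facts.

**Korn's inequality.** On a bounded connected Lipschitz domain and for $1<p<\infty$, every $\Psi$ with $D\Psi\in L^p$ satisfies $\|\Psi-\varrho\|_{W^{1,p}}\le C\|D\Psi\|_p$ for some rigid motion $\varrho$. By Morrey's inequality and scaling, on a disk of radius $R$ or on $B_{2R}\setminus B_R$ we get
$$\|\Psi-\varrho\|_\infty\le CR\|D\Psi\|_\infty .\tag{2}$$

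**Helmholtz projection.** The Leray projector $\mathbb P$ of $\Omega$ is bounded on $L^p$ for $1<p<\infty$ [SS].

**Classical solutions.** A datum in $\mathcal X$ that is smooth on $\overline\Omega$ and has vorticity of bounded support generates a global classical solution. See [MB] for the plane, [Ka] for bounded domains, [Ki] for exterior domains, and [GS2] for case (B). The vorticity is transported, and $v-V$ and $\partial_tv$ are $O(|x|^{-2})$. In particular $\mathcal E$ and $\|\operatorname{curl}v\|_{L^1}$ are conserved.

**Lemma 1.** *Every $u\in\mathcal X$, with vorticity $\omega$, is an $L^2$ limit of such smooth data $u^n$, with $\limsup\|\operatorname{curl}u^n\|_{\mathcal M}\le\|\omega\|_{\mathcal M}$. If $\omega$ has bounded support, we can take $u^n-u$ supported in a fixed bounded subset of $\overline\Omega$. In case (B), if $\omega\ge0$ has bounded support, we can instead take $\operatorname{curl}u^n\ge0$, supported in a fixed disk.*

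*Proof.* Write $u-V=\nabla^\perp\psi$. Replace $\psi$ by $\chi_R(\psi-c_R)$, where $c_R$ is its mean on $B_{2R}\setminus B_R$. By the Poincaré and Cauchy–Schwarz inequalities, as $R\to\infty$ this changes $u$ by $o(1)$ in $L^2$, and the new vorticity is $\chi_R\omega+o(1)$ in total variation. So we may assume that $\operatorname{supp}\omega$ and $\partial\Omega$ lie in $B_R$.

On $U=\Omega\cap B_{4R}$, the stream function of $u$ is the sum of a harmonic function, smooth on $\overline U$, and some $\psi_0\in H^1_0(U)$. Using the Dirichlet heat semigroup of $U$, set
$$u^n=u+\nabla^\perp\big(\chi_R(e^{\Delta/n}\psi_0-\psi_0)\big).$$
Then $u^n$ is smooth on $\overline\Omega$ and converges to $u$. Its vorticity is $\chi_Re^{\Delta/n}\omega+r_n$, where $r_n$ is smooth, is supported in the annulus, and tends to $0$ in $L^2$. The semigroup preserves positivity and contracts total variation. For the last assertion, subtract the Biot–Savart field of $r_n$, which tends to $0$ in $L^2$ [GS1, §3.1]. ∎

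The same construction with $V=0$ shows that $\mathcal T$ is dense in $\mathcal H$.

**Lemma 2.** *(i) For $u\in\mathcal X$ and $R'\ge R\ge1$,*
$$[V_{R'}-V_R]+|\mathcal B(u,V_{R'}-V_R)|\le CR^{-1}(1+\|u-V\|^2).$$
*(ii) For $\Psi\in\mathcal T$ and $u\in\mathcal H$, we have $\int V\otimes V:D\Psi=0$ and*
$$\Big|\int V\otimes u:D\Psi\Big|\le C(\|u\|+\|\operatorname{curl}u\|_{\mathcal M})[\Psi].$$

*Proof.* (i) By dyadic summation, assume $R'\le2R$. The gradient of the test field is $O(R^{-2})$ and is supported in an annulus on which $\int|u|^2\le C(1+\|u-V\|^2)$. The rotational part of (1) vanishes on circular fields. Cauchy–Schwarz gives the bound.

(ii) For radial $k$, the field $\operatorname{div}(k\,x^\perp\otimes x^\perp)=-kx$ is a gradient. This gives the first identity.

For the second, cut off the stream function of $u$ near the obstacles, away from $\operatorname{supp}V$. We may then assume $u=\mathsf K*\omega$ in the plane, with $\mathsf K(x)=x^\perp/(2\pi|x|^2)$ and $|\omega|(\mathbb R^2)\le C(\|u\|+\|\operatorname{curl}u\|_{\mathcal M})$. The circular field $u^\circ(x)=\mathsf K(x)\,\omega(B_{|x|})$ contributes zero, as before. Finally $\int|u-u^\circ|\,|x|^{-1}\le C|\omega|(\mathbb R^2)$, because
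$$\int\big|\mathsf K(x-y)-\mathsf K(x)1_{|x|>|y|}\big|\,\frac{dx}{|x|}$$
is finite and independent of $y\neq0$. ∎

### Dissipative solutions

We use the energy-variational formulation of [EL], with the test class $\mathcal T$. A weakly continuous path $v$ is a *dissipative solution at level* $E(t)$ if its *defect* $d=E-\mathcal E(v)$ is bounded, measurable and nonnegative, and
$$\frac{d}{dt}(v,\Psi)\le\mathcal B(v,\Psi)+d\,[\Psi]\qquad\text{for all }\Psi\in\mathcal T.\tag{3}$$
The inequality is understood after integration over any time interval. The level may always be raised. If $d=0$, then $v$ is a weak solution.

**Lemma 3.** *Let $v_0\in\mathcal X$, $E_0=\mathcal E(v_0)$ and $T<\infty$.*

*(i) Dissipative solutions on $[0,T]$ with datum $v_0$ and level $E\le E_0$ satisfy $\|v-V\|^2+d\le C_T(1+E_0)$. They are weakly equicontinuous. They take values in a convex, weakly compact set on which $\lambda$ is affine and weakly continuous.*

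*(ii) There is such a solution at level $E_0$ with $\|\operatorname{curl}v(t)\|_{\mathcal M}\le\|\operatorname{curl}v_0\|_{\mathcal M}$.*

*Proof.* (i) Test (3) with $\pm V_R$ and use Lemma 2(i), noting that $V_1=0$. This gives
$$|\lambda(v(t))|\le C\int_0^t(1+\|v-V\|^2+d).$$
Since $\|v-V\|^2+d\le E_0-2\lambda(v)$, Gronwall's lemma gives the bound. Equicontinuity follows from (3). We also get $|(v(t)-v_0,V_{R'}-V_R)|\le C/R$ for $R'\ge R$. These inequalities and the norm bound define the required set, on which the limit defining $\lambda$ is uniform.

(ii) Let $v^n$ be the classical solutions with the data of Lemma 1. By (i), a subsequence converges weakly at every time to a weakly continuous $v$. Conservation of energy and uniformity of the limit in $R$ give $\|v^n(t)-V\|^2\to E_0-2\lambda(v(t))$. Hence
$$\|v^n(t)-v(t)\|^2\to E_0-\mathcal E(v(t))=d(t).$$
The term $b$ is weakly continuous, since $q$ is finite-dimensional. So $\limsup\mathcal B(v^n,\Psi)\le\mathcal B(v,\Psi)+d[\Psi]$, and Fatou's lemma gives (3). ∎

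We record three operations on dissipative solutions.

*Limits.* On the set in (i), $\mathcal E$ and $[\Psi]\mathcal E-\mathcal B(\cdot,\Psi)$ are weakly lower semicontinuous. Indeed, the quadratic form $[\Psi]\|u\|^2-\int u\otimes u:D\Psi$ is nonnegative. Thus (3) at level $E_0$ passes to weak limits.

*Restarts.* At a time $t_1$ we may continue $v$ by Lemma 3(ii), with datum $v(t_1)$. From then on the level is $\mathcal E(v(t_1))$.

*Averages.* Let $\mathbb E$ be a probability average, $\bar u=\mathbb Eu$ and $u'=u-\bar u$. Then
$$\begin{aligned}\mathbb E\,\mathcal E(u)&=\mathcal E(\bar u)+\mathbb E\|u'\|^2,\\ \mathbb E\,\mathcal B(u,\Psi)&\le\mathcal B(\bar u,\Psi)+[\Psi]\,\mathbb E\|u'\|^2+\mathbb E\,b(q_{u'};u',\Psi).\end{aligned}\tag{4}$$
In case (W), an average of dissipative solutions is therefore dissipative at the averaged level.

## 3. Convex integration with almost no waste of energy

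This section covers both (W) and (B). For a linear functional $\Lambda$ on $\mathcal T$, put $\|\Lambda\|_*=\sup\{\Lambda(\Psi):[\Psi]\le1\}$. For a symmetric matrix field $\mathsf R\in L^1(\Omega)$, put $\langle\mathsf R\rangle(\Psi)=\int\mathsf R:D\Psi$.

Let $I$ be an open interval. A *subsolution* is a path $v\in C^1(I;\mathcal X)$ whose residual
$$\Lambda_v(t)=(\partial_tv,\cdot)-\mathcal B(v,\cdot)$$
has finite norm $\|\cdot\|_*$ and is continuous in that norm.

**Lemma 4.** *Let $\Lambda=\Lambda_v(t)$ for a subsolution $v$. Let $\rho>\|\Lambda\|_*$ and $\kappa>0$. There is a positive semidefinite $\mathsf R\in L^1(\Omega)$ with $\int\operatorname{tr}\mathsf R=\rho$ and $\|\Lambda-\langle\mathsf R\rangle\|_*\le\kappa$.*

*Proof.* A rigid motion can be cut off far away at arbitrarily small cost in $[\cdot]$. For a translation, cut off its stream function at a large radius. For $x^\perp$, multiply by a slowly varying function of $\log|x|$. So $\Lambda$ extends, with the same norm, to the fields with $[\Psi]<\infty$ that are rigid near infinity.

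Fix a small $\delta>0$. Choose $\Psi_0\in\mathcal T$ with $[\Psi_0]\le1$ and $\Lambda(\Psi_0)\ge\|\Lambda\|_*-\delta$. Choose $B_R$ containing $\operatorname{supp}\Psi_0$ and $\partial\Omega$.

Consider the fields supported in $\overline B_{2R}$ that are $H^1$ in $\Omega$, with norm $\|\Psi\|_{H^1(\Omega)}+|q_\Psi|$. By the theorems of Korn and Rellich, $D$ has closed range in $L^2$ on this space. The functional $(\partial_tv,\cdot)-b(q_v;v,\cdot)$ is continuous there. It vanishes on the kernel of $D$, since $\|\Lambda\|_*<\infty$. Hence it is represented by an $L^2$ stress, while $v\otimes v$ is locally integrable.

It follows that $\{D\Psi:\Psi\in\mathcal T,\ \operatorname{supp}\Psi\subset\overline B_{2R}\}$ is weak-$*$ closed in $L^\infty$, and that $\Lambda$ is weak-$*$ continuous on it. Both facts persist if $\Psi$ is allowed to be rigid outside $B_{2R}$, which adds at most three dimensions.

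The weak-$*$ continuous functionals on a weak-$*$ closed subspace of $L^\infty$ form, isometrically, a quotient of $L^1$. So there is $\mathsf R$ with $\int|\mathsf R|\le\|\Lambda\|_*+\delta$, where $|\cdot|$ is the trace norm, such that $\Lambda=\langle\mathsf R\rangle$ on the fields that are rigid outside $B_{2R}$. If $\Omega$ is bounded, these include all of $\mathcal T$.

Otherwise, testing with $\Psi_0$ gives $\int_{|x|>R}|\mathsf R|\le2\delta$. Given $\Psi\in\mathcal T$ with $[\Psi]\le1$, take $\varrho$ from (2) on $B_{2R}\setminus B_R$. Write $\Psi-\varrho=\nabla^\perp\varphi$, with $|\varphi|\le CR^2$ on that annulus, and put $\Psi''=\nabla^\perp((1-\chi_R)\varphi)$. Then $\Psi-\Psi''$ is rigid outside $B_{2R}$, the field $\Psi''$ vanishes on $B_R$, and $[\Psi'']\le C$ for an absolute constant $C$. Since $[\Psi_0\pm\Psi''/C]\le1$, we have $|\Lambda(\Psi'')|\le C\delta$. Thus $\|\Lambda-\langle\mathsf R\rangle\|_*\le3C\delta$.

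Finally, scalar matrix fields pair to zero with $D\Psi$. Replace $\mathsf R$ by $\mathsf R-\lambda_{\min}(\mathsf R)\mathrm{Id}$, which is nonnegative and has trace at most $|\mathsf R|$. Then add a nonnegative scalar matrix field to make the total trace equal to $\rho$. ∎

Let $Y$ be the Banach space of $w\in\mathcal H\cap L^{3/2}$ with $q_w=0$ and $\operatorname{curl}w\in L^1(\Omega)$. Since $V\in L^3$, for $w\in Y$ we have
$$\mathcal E(v+w)-\mathcal E(v)=\int_\Omega(|w|^2+2v\cdot w).$$

In case (B), let $(\Phi_i)$ be a basis of the span of the three Kirchhoff potentials [GS1, §3.3]. These are the decaying harmonic functions whose normal derivatives are normal traces of rigid motions. Their Hessians are bounded and linearly independent. We can therefore fix symmetric $T_i\in C_c^\infty(\Omega)$ with $\int\operatorname{div}T_i\cdot\nabla\Phi_j=\delta_{ij}$. In case (W) these families are empty.

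The next lemma uses the jets of [BCV], the idea from [BCK] of recovering a stress from the time average of a moving block, and a time corrector as in [CL].

**Lemma 5.** *Let $v$ be a subsolution, $0<\theta<1$, $a\in C_c^\infty(I)$, and $\alpha=\max|a|>0$. Let $\xi$ be a unit vector and $\gamma$ a probability density on $\Omega$. Assume that each function $\nabla^2\Phi_i:\xi\otimes\xi$ oscillates by at most $\theta$ on $\{\gamma>0\}$.*

*Then there is $w\in C^\infty(I;Y)$, vanishing for $t\notin\operatorname{supp}a$ and with $\sup_t\|w\|_{3/2}$ as small as desired, such that $v+w$ is a subsolution and*
$$\big\|\Lambda_{v+w}-\Lambda_v+a^2\langle\gamma\,\xi\otimes\xi\rangle\big\|_*+\big|\mathcal E(v+w)-\mathcal E(v)-a^2\big|\le C\theta\alpha^2,$$
$$\|w\|+\|\operatorname{curl}w\|_1\le C\alpha/\theta .$$
*The constant $C$ depends only on $\Omega$.*

*Proof.* Choose axes with $\xi=e_1$.

*Step 1: the jet.* Fix $\Xi\in C_c^\infty(B_1)$, even in $x_2$, with $\|\partial_2^2\Xi\|_2=1$. For a small $\delta>0$ put
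$$\Xi_\delta(x)=\delta\theta^3\,\Xi\Big(\frac{x_1}{\delta},\frac{x_2}{\delta\theta^2}\Big),\qquad W=\nabla^\perp\partial_2\Xi_\delta,\qquad Q=W_1^2 .$$
Then $W=\operatorname{div}N$, where $N$ is symmetric with $N_{11}=0$, $N_{12}=-\partial_2\Xi_\delta$ and $N_{22}=2\partial_1\Xi_\delta$. The function $Q$ is even in $x_2$, and $\int Q=1$. Scaling gives
$$\begin{gathered}\|W\otimes W-Qe_1\otimes e_1\|_1\le C\theta^2,\qquad \|\operatorname{curl}W\|_1\le C/\theta,\\ \|N\|_1\le C\delta^2,\quad \|\partial_1N\|_1\le C\delta\theta^3,\quad \|Q\|_2\le \frac C{\delta\theta},\quad \|\partial_2Q\|_1\le \frac C{\delta\theta^2}.\end{gathered}\tag{5}$$

*Step 2: its path.* Fix $\zeta\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\zeta(s-k)^2=1$. For $0<L\le\theta$, let $\phi$ be a radial mollifier supported in $B_{\theta L}$, and set
$$\Gamma(x)=\int\zeta(s)^2\phi(x-Lse_1)\,ds .$$
This is a probability density supported in $B_{2L}$.

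We can choose $L$ and points $y_1,\dots,y_P\in\{\gamma>0\}$, with $P\ge2$, distinct second coordinates and $\overline B_{3L}(y_j)\subset\Omega$, so that
$$\bar\gamma=\frac1P\sum_j\Gamma(\cdot-y_j)\quad\text{satisfies}\quad\|\bar\gamma-\gamma\|_1\le\theta .$$
To do so, restrict $\gamma$ to a large compact set and normalize it. Take $L$ small enough that convolution with $\Gamma$ changes this density little in $L^1$. Then sample the $y_j$ independently from it and use the law of large numbers in $L^1$.

Extend $(y_k)$ periodically and set
$$\Sigma(s,x)=\sum_k\zeta(s-k)^2\phi\big(x-y_k-L(s-k)e_1\big).$$
This function is $P$-periodic in $s$, with mean $\bar\gamma$. Hence $G(s,\cdot)=\int_0^s(\Sigma-\bar\gamma)$ is smooth and periodic. All these choices are now fixed. Below, $o(1)$ refers to $\delta\to0$, uniformly in $t$.

*Step 3: the perturbation.* Put
$$U=\frac{\alpha}{\delta\theta^2},\qquad \tau=\frac LU,\qquad \zeta_k(t)=\zeta(t/\tau-k),\qquad x_k(t)=y_k+L(t/\tau-k)e_1 .$$
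Define $f=f_0+f_1+f_2$ by
$$f_0=a\sum_k\zeta_kW(x-x_k),\qquad f_1=\frac{a^2}U\sum_k\zeta_k^2\,(Q-\phi)(x-x_k)\,e_1,\qquad f_2=-a^2\tau\,\partial_1G(t/\tau,x)\,e_1 .$$
These fields are supported in a fixed compact subset of $\Omega$ and are orthogonal to all rigid motions. The field $f_0$ is divergence free. At most two jets are present at any time, and for small $\delta$ their supports are disjoint.

Let $A=\sum_k\zeta_k^2Q(x-x_k)$, a probability density at each time. For small $\delta$, (5) gives
$$\|f_0\otimes f_0-a^2Ae_1\otimes e_1\|_1\le C\theta\alpha^2,\quad \|f_1+f_2\|_2\le C\theta\alpha,\quad \|\operatorname{curl}f\|_1\le C\alpha/\theta .\tag{6}$$
Scaling also gives $\|f\|_{3/2}=o(1)$.

The derivative $\partial_tf_0$ is the divergence of the symmetric tensor
$$\sum_k\big((a\zeta_k)'N-Ua\zeta_k\partial_1N\big)(x-x_k),$$
whose $L^1$ norm is at most $C\theta\alpha^2+o(1)$. Direct differentiation gives
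$$\partial_t(f_1+f_2)+a^2\partial_1(A-\bar\gamma)e_1=\sum_k\frac{(a^2\zeta_k^2)'}{U}(Q-\phi)(x-x_k)e_1-(a^2)'\tau\,\partial_1G\,e_1 .$$
The coefficients in the sum are $O(\alpha^2/L)$. Each field $(Q-\phi)e_1$ is orthogonal to rigid motions, has $L^1$ norm at most $2$, and is supported in $B_{\theta L}$. By (2), its pairing with any $\Psi$ is at most $C\theta L\|D\Psi\|_\infty$. The last term is the divergence of a stress that is $o(1)$ in $L^1$.

Thus, for small $\delta$ and every vector field $\Psi$ on $\Omega$ with $D\Psi$ bounded,
$$\Big|\int\partial_tf\cdot\Psi-a^2\int(A-\gamma)\,\partial_1\Psi_1\Big|\le C\theta\alpha^2\|D\Psi\|_\infty .\tag{7}$$

*Step 4: projection.* Put $c_i(t)=\int f\cdot\nabla\Phi_i$, so that $c_i=o(1)$. Apply (7) to $\nabla\Phi_i$. The density $A$ is supported in the disks $B_{3L}(y_j)$, so the oscillation hypothesis gives $|c_i'|\le C\theta\alpha^2$. Therefore
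$$\tilde f=f-\sum_ic_i\operatorname{div}T_i$$
also satisfies (7). It is orthogonal to rigid motions and to every $\nabla\Phi_i$.

Set $w=\mathbb P\tilde f=\tilde f-\nabla\pi$, extended by zero outside $\Omega$. Then
$$\operatorname{curl}w=\operatorname{curl}\tilde f,\qquad \|w-f_0\|_2\le C\theta\alpha,\qquad \|w\|_{3/2}=o(1).$$
In case (B), $\pi$ is bounded at infinity, and Green's formula gives
$$\int_{\partial\Omega}\pi\,\partial_n\Phi_i=\int_\Omega\tilde f\cdot\nabla\Phi_i=0.$$
So $\pi$ exerts no force or torque on $S$. In both cases, $(w,\Psi)=\int\tilde f\cdot\Psi$ for $\Psi\in\mathcal T$. Hence
$$(\Lambda_{v+w}-\Lambda_v)(\Psi)=\int\partial_t\tilde f\cdot\Psi-\int(w\otimes w+2v\otimes w):D\Psi-b(q_v;w,\Psi).\tag{8}$$

*Step 5: the terms involving $v$.* The set $\{v(t)-V:t\in\operatorname{supp}a\}$ is compact in $L^2$, and $V\in L^3$. Since $w$ is bounded in $L^2$ and tends to zero in $L^{3/2}$, we get $\|v\otimes w\|_1=o(1)$.

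In case (B), take $B_R$ containing $S$ and the support of $\tilde f$. Normalize $\pi$ to have mean zero on $\Omega\cap B_{2R}$. By (1),
$$b(q;w,\Psi)=-\int_\Omega\big(\tilde f-\nabla(\chi_R\pi)\big)\cdot L_q\Psi .$$
If $\Psi$ is a rigid motion, then $L_q\Psi$ is constant and this integral vanishes by Step 4. Korn's inequality in $L^3$ therefore gives $\|b(q;w,\cdot)\|_*\le C_R|q|\,\|\tilde f\|_{3/2}=o(1)$.

Every term of (8) is continuous in $t$ for $\|\cdot\|_*$. For the first term this follows from Korn's inequality, since $\tilde f$ is smooth and orthogonal to rigid motions. The estimates now follow from (6)–(8). ∎

**Proposition 6.** *Let $v$ be a subsolution on $I$. Let $e,\eta,\kappa$ be positive continuous functions on $I$, with $\eta\le\frac12$ and*
$$\|\Lambda_v\|_*\le(1-\eta)e .$$
*There is $w\in C(I;Y)$ such that $v+w$ satisfies the weak formulation on $I$ and, at every time,*
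$$\mathcal E(v+w)-\mathcal E(v)=e,\qquad \|w\|+\|\operatorname{curl}w\|_1\le C\eta^{-3}\sqrt e,\qquad \|w\|_{3/2}\le\kappa .$$

*Proof.* Put $\rho=(1-\eta/2)e$ and $\theta=c_*\eta$, where $c_*>0$ is a small constant. Choose a locally finite partition $\sum_l\vartheta_l^2=1$, with $\vartheta_l\in C_c^\infty(I)$ and each time in at most two supports. Choose $t_l\in\operatorname{supp}\vartheta_l$, and let a subscript $l$ denote the value at $t_l$. Make the partition so fine that, on $\operatorname{supp}\vartheta_l$, the functions $e$ and $\theta$ vary by a factor of at most $2$, and
$$\|\Lambda_v-\Lambda_v(t_l)\|_*+|\rho-\rho_l|\le\theta_le_l .$$

Lemma 4 gives $\mathsf R_l\ge0$, of total trace $\rho_l$, that represents $\Lambda_v(t_l)$ up to an error $\theta_le_l$. Diagonalize it pointwise and round its eigenvectors to $O(\theta_l^{-1})$ directions. For each direction $\xi$, split $\Omega$ into $O(\theta_l^{-3})$ measurable sets on which the functions $\nabla^2\Phi_i:\xi\otimes\xi$ oscillate by at most $\theta_l$. We obtain
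$$\Big\|\mathsf R_l-\sum_{j=1}^{N_l}\alpha_j^2\gamma_j\,\xi_j\otimes\xi_j\Big\|_1\le C\theta_le_l,\qquad \sum_j\alpha_j^2=\rho_l,\qquad N_l\le C\theta_l^{-4},$$
where each pair $(\gamma_j,\xi_j)$ satisfies the hypothesis of Lemma 5.

Apply that lemma successively for all $(l,j)$, with $a=\alpha_j\vartheta_l$. The sum $w_1$ of the perturbations is locally finite, and we can arrange $\|w_1\|_{3/2}\le\kappa/2$. Since $\sum_j\alpha_j\le\sqrt{N_l\rho_l}$,
$$\|w_1\|+\|\operatorname{curl}w_1\|_1\le C\eta^{-3}\sqrt e .$$
If $c_*$ is small, we also have
$$\|\Lambda_{v+w_1}\|_*+|\mathcal E(v+w_1)-\mathcal E(v)-\rho|\le C\theta e\le\eta e/16 .$$

The remaining energy $e_1=e-\mathcal E(v+w_1)+\mathcal E(v)$ lies between $7\eta e/16$ and $9\eta e/16$. Hence $0<e_1\le e/2$ and $\|\Lambda_{v+w_1}\|_*\le e_1/2$. Repeat the construction with $\eta=\frac12$, halving the $L^{3/2}$ tolerance each time. Then $e_n\le2^{-n}e$, the series $\sum w_n$ converges locally uniformly in $Y$, and the residuals tend to zero. ∎

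## 4. Proof of Theorem 1

**Proposition 7.** *Under the assumptions of Theorem 1, put $E_0=\mathcal E(v_0)$. There are $T>0$ and a weak solution on $[0,T]$ such that:*

- *for $t<T$, $\ \mathcal E(v(t))=E_0$ and $\|\operatorname{curl}v(t)\|_{\mathcal M}\le M+\varepsilon$;*
- *$\mathcal E(v(T))\le E_0$ and $\|\operatorname{curl}v(T)\|_{\mathcal M}\le M$.*

*Proof.* *Step 1: the largest possible defect.* Let $\mathcal D$ be the set of dissipative solutions on $[0,1]$ with datum $v_0$, level $E_0$, and $\|\operatorname{curl}v(t)\|_{\mathcal M}\le M$. By Section 2, it is nonempty, convex, compact for uniform weak convergence, and stable under restarts. Lemma 2(ii) and (3) give, for $v\in\mathcal D$,
$$|(v(t)-v(s),\Psi)|\le C_1|t-s|\,[\Psi].\tag{9}$$
When $\beta=0$, this needs no vorticity bound. Define
$$h(t)=\max\{E_0-\mathcal E(v(s)):v\in\mathcal D,\ s\le t\}.$$
By compactness and semicontinuity, the maximum is attained and $h$ is right-continuous. It is non-decreasing, and $h(0)=0$. Applying (4) to a midpoint gives
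$$\|u(t)-\tilde u(t)\|^2\le4h(t)\qquad\text{for }u,\tilde u\in\mathcal D.\tag{10}$$
If $h(T)=0$ for some $T>0$, any element of $\mathcal D$ is the required solution on $[0,T]$. Assume from now on that $h>0$ on $(0,1]$.

*Step 2: a margin comparable to a power of $h$.* For large $k$ let $t_k=\min\{t:h(t)\ge2^{-k}\}$. These times are positive and tend to $0$. Some element of $\mathcal D$ has defect at least $2^{-k}$ at time $t_k$. Restarting it there gives $v_k\in\mathcal D$, dissipative at level $E_0-2^{-k}1_{t\ge t_k}$.

Take $k_0$ large. Choose weights $\mu_k\ge2^{-k/12}$, for $k>k_0$, with sum $1$. Then $v=\sum\mu_kv_k$ belongs to $\mathcal D$ and is dissipative at level $E_0-g$, where
$$g(t)=\sum_{k:\,t_k\le t}\mu_k2^{-k}.$$
Fix $0<T<t_{k_0}$. For $0<t\le T$ there is $k>k_0$ with $2^{-k}\le h(t)<2^{1-k}$. Therefore
$$g(t)\ge(h(t)/2)^{13/12}.\tag{11}$$

*Step 3: regularization in time.* Choose $\tau$ continuous on $[0,T]$ and smooth on $(0,T]$, with
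$$\tau(0)=0,\qquad 0<\tau'(t)\le c\,g(t/2),\qquad c\le\min\{1/4,\ 1/(4C_1)\}.$$
For $0\le s\le2$, put $v^s(t)=v(t-s\tau(t))$. Note that $t-s\tau(t)\ge t/2$. By (9), this change of time adds at most $2C_1\tau'[\Psi]$ to the right side of (3). So $v^s$ is dissipative at level $E_0-\frac12g(t-s\tau(t))$. After a restart at $T$, it belongs to $\mathcal D$.

If $t-\tau(t)\le t'\le t''\le t$, then $v(t')=v^s(t'')$ for some $s\in[0,2]$. Hence (10) gives
$$\|v(t')-v(t'')\|^2\le4h(t'').\tag{12}$$

Fix a smooth probability density compactly supported in $(0,1)$. Let $\bar v(t)$, $\bar g(t)$ and $\bar h(t)$ be the averages of $v$, $g$ and $h$ at the times $t-s\tau(t)$, with $s$ distributed according to this density. Then $\bar v$ is smooth in $t>0$ with values in $\mathcal X$, tends weakly to $v_0$ at $t=0$, and has vorticity bounded by $M$.

Its residual is continuous for $\|\cdot\|_*$. For $\partial_t\bar v$ this follows from (9) and the smoothness of the kernel. For $\mathcal B(\bar v,\cdot)$ it follows from Lemma 2(ii): if $\beta\ne0$, then $M<\infty$ and the averaged vorticity is continuous in total variation. Thus $\bar v$ is a subsolution on $(0,T)$.

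Put $e=E_0-\mathcal E(\bar v)$. By (4),
$$e\ge\bar g>0,\qquad \|\Lambda_{\bar v}\|_*\le e-\bar g/2 .$$
Again by (4), $e$ is the average of $E_0-\mathcal E(v)$ plus the variance of $v$. The first is at most $\bar h$. The variance is half the mean square distance between two samples, so (12) bounds it by $4\bar h$. Hence $e\le5\bar h$. Jensen's inequality and (11) now give
$$\bar g\ge(e/10)^{13/12}.\tag{13}$$

*Step 4: removal of the stress.* Proposition 6 applies with $\eta=e^{1/12}/50$. Take $\kappa$ tending to zero at $0$ and $T$. We obtain a solution $\bar v+w$ on $(0,T)$ with energy exactly $E_0$ and
$$\|w\|+\|\operatorname{curl}w\|_1\le Ce^{1/4}\le C2^{-k_0/4}.$$
This is at most $\varepsilon$ when $k_0$ is large. At both endpoints $w$ tends weakly to zero. The solution therefore extends to $[0,T]$, with end values $v_0$ and $\bar v(T)$. ∎

*Proof of Theorem 1.* Consider weak solutions on intervals $[0,T]$ that have non-increasing energy, are right-continuous on $[0,T)$, have vorticity bounded by $M+\varepsilon$, and have vorticity bounded by $M$ at time $T$. Order them by extension.

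None is maximal, by Proposition 7 applied at time $T$. The extension is right-continuous because weak continuity, continuity of $\lambda$ and constant energy imply strong continuity.

Suppose the final times of a chain increase to $T_*<\infty$. By Lemma 3(i), the union has a weak limit at $T_*$. Lower semicontinuity along the final times preserves the monotonicity of the energy and the vorticity bound $M$. So the chain has an upper bound.

By Zorn's lemma, some chain must have unbounded final times. Its union is the required solution. ∎

**Remark.** The proof gives a local alternative. If $h(T)=0$ for some $T>0$, the classical approximations of Lemma 3 converge strongly on $[0,T]$ to a single conservative solution. Otherwise Theorem 1 has infinitely many solutions, since the first energy drop can be placed at any small time $T$.

## 5. The free rigid body

### Proof of Theorem 2(a)

By Lemma 1, write $v_0=v_0^\sharp+u$, where $v_0^\sharp$ is a smooth datum, $q_u=0$, $u$ is supported in a fixed disk, and $\|u\|$ is arbitrarily small. Automatically $\int u=0$. By moving a small multiple of a fixed smooth field from $u$ to $v_0^\sharp$, we also arrange $\int u\cdot x^\perp=0$.

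Let $v^\sharp$ be the classical solution with datum $v_0^\sharp$, and put $\bar v=v^\sharp+(1-t)u$ on $(0,1)$. The functionals $(u,\cdot)$ and $b(q;u,\cdot)$ vanish on rigid motions. By Korn's inequality and Lemma 3(i), $\bar v$ is a subsolution with $\|\Lambda_{\bar v}\|_*\le C\|u\|$, uniformly along the approximation. Its energy is $\mathcal E(v_0)+o(1)$, and its vorticity is bounded by $3M+o(1)$.

Apply Proposition 6 with $\eta=\frac12$, a small constant $e>2C\|u\|$, and $\kappa$ tending to zero at both endpoints. Continue by $v^\sharp$ for $t\ge1$. ∎

### Proof of Theorem 2(b)

After a reflection, assume $\omega_0=\operatorname{curl}v_0\ge0$. Assume also $M>0$, since otherwise the datum is smooth. Put $E_0=\mathcal E(v_0)$.

The new difficulty is the last term of (4), which destroys convexity. We first confine the vorticity, which makes that term local. We then include it in a larger convex class.

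*Step 1: confinement.* The argument uses the symmetrization familiar from [ISG]. Put $\langle x\rangle=(1+(|x|-R_V)_+^2)^{1/2}$, and choose $R_0$ with $\langle x\rangle\le R_0-1$ on $\operatorname{supp}\omega_0$. For a large constant $c_0$, set
$$s(t,x)=R_0+c_0t-\langle x\rangle,\qquad R=R_V+R_0+c_0 .$$
On $0\le t\le1$ we impose
$$I_n(t):=\int_\Omega e^{-ns(t,x)}\,\omega(t,dx)\le Mn^{-2}\qquad\text{for all integers }n\ge1.\tag{14}$$
This holds at $t=0$. For $\omega\ge0$, it forces $\operatorname{supp}\omega(t)\subset\overline B_R$.

Let $\mathcal K$ be the set of $u\in\mathcal X$ with $\mathcal E(u)\le E_0$ whose vorticity $\omega$ is nonnegative, has mass at most $M$, and is supported in $\overline B_R$. Let $\psi_V$ be the stream function of $V$ that vanishes near $S$. On $\mathcal K$ we have $\lambda(u)=-\int\psi_V\,d(\omega-\omega_0)$. Hence $\mathcal K$ is convex and weakly compact, and $\|u-V\|^2\le C\log R$ on it.

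We claim that, for large $c_0$, restarts preserve $\mathcal K$ and (14). Use the nonnegative approximations of Lemma 1. Their masses converge, so each $I_n$ converges at the restart time.

For the resulting classical solutions, $v-\mathsf K*\omega$ is harmonic outside $S$ and decays at infinity. Lemma 3(i), the mean value property and the maximum principle give
$$|v-\ell_v-\mathsf K*\omega|\le C\sqrt{\log R}\qquad\text{for }|x|\ge R_V .$$
The weight $e^{-ns}$ is radial and is constant in $x$ on $B_{R_V}$. The transport equation, symmetrized in $x$ and $y$, gives
$$I_n'\le n\big(C\sqrt{\log R}-c_0\big)I_n+Cn\iint e^{-ns(x)}\min\{n,|x-y|^{-1}\}\,\omega(dx)\,\omega(dy).$$

Fix $N$, and suppose that $n^2I_n\le2M$ for all $n\le N$. Then $\omega(\{s\le\delta\})\le C\min(\delta^2,1)$ for $\delta\ge1/N$. Since $s$ is $1$-Lipschitz in $x$, dyadic summation gives, for $n\le N$,
$$\int\min\{n,|x-y|^{-1}\}\,\omega(dy)\le C(1+ns_+(x)^2),\qquad \int e^{-ns}s_+^2\,\omega\le Cn^{-4}.$$
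Consequently
$$I_n'\le n\big(C\sqrt{\log R}-c_0\big)I_n+Cn^{-2},$$
with $C$ independent of $N$ and $c_0$. For large $c_0$, the right side is negative whenever $n^2I_n\ge M$. Thus $\max_{n\le N}n^2I_n$, initially at most $M+o(1)$, remains at most $M+o(1)$. Passing to the limit and then letting $N\to\infty$ proves the claim. Fix such a $c_0$.

*Step 2: local estimates.* The fields with $D\varrho=0$ in $\Omega$ form a finite-dimensional space. Let $(\varrho_j)$ be a basis. Let $Z_j\in\mathcal H$ represent the functional $(\chi_R\varrho_j,\cdot)$ on $\mathcal H$. Its vorticity is smooth and supported in $B_{2R}$. Put
$$\mathcal Z=\operatorname{span}(Z_j),\qquad [\Psi]_+=\max\big\{[\Psi],\ \max_j|(Z_j,\Psi)|\big\},$$
and let $\|\cdot\|_+$ be the dual norm. Korn's inequality and compactness give
$$\|\Psi\|_{H^1(\Omega\cap B_{6R})}+|q_\Psi|\le C[\Psi]_+ .$$

Let $u\in\mathcal H$ have vorticity supported in $B_{2R}$. Then $|u|\le C\|u\|\,|x|^{-2}$ outside $B_{3R}$, so $\int|V||u|\le C\|u\|$. Moreover, multiplying the stream function in (1) by $\chi_{3R}$ does not change $b(q;u,\Psi)$. Hence
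$$|b(q;u,\Psi)|\le K|q|\,\|u\|\,[\Psi]_+\tag{15}$$
for a constant $K$. The same cutoff bounds $b(q;V,\cdot)$. So, on bounded sets of states with vorticity in $B_{2R}$, the map $u\mapsto\mathcal B(u,\cdot)$ is bounded and Lipschitz for $\|\cdot\|_+$, and $\mathcal E$ is Lipschitz.

By Hahn–Banach, a functional with $\|\Lambda\|_+<\infty$ decomposes as
$$\Lambda=\Lambda'+(\Pi\Lambda,\cdot),\qquad \Pi\Lambda\in\mathcal Z,\quad \|\Lambda'\|_*\le\|\Lambda\|_+,\quad \|\Pi\Lambda\|\le C\|\Lambda\|_+ .\tag{16}$$
Testing with slow cutoffs of the $\varrho_j$ shows that the decomposition is unique. Thus $\Pi$ is linear.

The elements $\Psi_i\in\mathcal H$ that represent the three coordinates of $q_u$ are gradients of Kirchhoff potentials in $\Omega$. They are limits of test fields both in $\mathcal H$ and for $[\cdot]_+$. Define the acceleration $F(u)=(\mathcal B(u,\Psi_i))_i$. It is Lipschitz on $\mathcal K$.

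*Step 3: a convex class.* An *admissible pair at level* $E\le E_0$ consists of a weakly continuous path $v$ in $\mathcal K$, starting at $v_0$ and satisfying (14), and a Lipschitz function $\sigma\ge0$ with $\sigma(0)=0$. We require $d=E-\mathcal E(v)\ge0$ and
$$\frac{d}{dt}(v,\Psi)\le\mathcal B(v,\Psi)+\big(d+K\sigma\sqrt d\big)[\Psi]_+\qquad(\Psi\in\mathcal T),\tag{17}$$
$$\dot\sigma^2+|\dot q_v-F(u)|^2\le K^2\big(d+\|v-u\|^2\big)\qquad(u\in\mathcal K,\ \text{a.e. }t).\tag{18}$$
The function $\sigma$ records the spread of the body velocities that have been averaged. Let $\mathcal D$ now be the set of admissible pairs on $[0,1]$ at level $E_0$.

If (17) holds without its $\sigma$ term, then $|\dot q_v-F(v)|\le Cd$. Since $d$ is bounded, we may increase $K$ once so that (18) then holds with $\dot\sigma=0$. Hence $\mathcal D$ is nonempty and stable under restarts, with $\sigma$ kept constant after the restart.

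The set $\mathcal D$ is compact. Inequality (17) passes to the limit by the semicontinuity used for (3), together with upper semicontinuity of $d$. In (18), the right side is weakly continuous in $v$ and the left side is convex in the derivatives.

The class is also stable under countable averages. Given an average, put
$$\bar\sigma^2=\mathbb E\big(\sigma^2+|q_{v'}|^2\big),\qquad v'=v-\mathbb Ev .$$
The new defect is $\bar d=\mathbb E(d+\|v'\|^2)$. Inequality (17) follows from (4), (15) and
$$\mathbb E\big(\sigma\sqrt d+|q_{v'}|\,\|v'\|\big)\le\bar\sigma\sqrt{\bar d}.$$
For (18), use $\dot{\bar\sigma}^2\le\mathbb E(\dot\sigma^2+|\dot q_{v'}|^2)$ and the variance identity on both sides.

Define $h$ as in Section 4, using this class. It has the same properties, including (10). Taking $u=v(t)$ in (18) gives
$$\sigma(t)\le K\int_0^t\sqrt h .\tag{19}$$

*Step 4: reduction.* It suffices to construct a weak solution up to a time at which its vorticity has bounded support and its energy is strictly below $E_0$. Up to that time, its energy must be at most $E_0$ and its vorticity at most $M$ plus an arbitrarily small amount. Part (a), with a small enough tolerance, then continues it forever.

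If $h(1)=0$, we have a conservative solution on $[0,1]$ whose final state satisfies the original hypotheses, and we start again at time $1$. If this recurs forever, we are done.

Otherwise let $t_*=\inf\{t:h(t)>0\}$. Every element of $\mathcal D$ is a weak solution on $[0,t_*]$. If $h(t_*)>0$, one of them has energy strictly below $E_0$ at $t_*$, and we are done. It remains to treat the case $h(t_*)=0$, with $h>0$ afterwards.

*Step 5: paying for the averaging error.* Define $t_k\to t_*$ and the restarted solutions $v_k$ as in Section 4. Put
$$\nu_k=2^{k/2}\int_{t_*}^{t_{k-1}}\sqrt h .$$
The condition $t<t_{k-1}$ means $h(t)<2^{1-k}$. Summing a geometric series under the integral therefore gives
$$\sum_{k>k_0}\nu_k\le C(t_{k_0}-t_*).$$
Given any large $K_1$, we can thus take $k_0$ large and choose weights $\mu_k\ge2^{-k/12}+2K_1\nu_k$ with sum $1$. Fix $T\in(t_*,t_{k_0})$. The average $v=\sum\mu_kv_k$ has level $E_0-g$, and on $(t_*,T]$
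$$g\ge(h/2)^{13/12},\qquad g(t)\ge K_1\sqrt{h(t)}\int_{t_*}^t\sqrt h\ \ge\ K_1\int_{t_*}^th .\tag{20}$$
Take $K_1\ge2K^2$. Then (19) gives $K\sigma\sqrt d\le g/2$. Hence, up to time $T$, $v$ satisfies (17) without its $\sigma$ term at level $E_0-g/2$.

Now repeat Step 3 of Section 4, with $\tau=0$ before $t_*$ and $0<\tau'(t)\le c\,g((t+t_*)/2)$ afterwards. Estimate (9) holds with $[\cdot]_+$. For small $c$, the delayed paths satisfy (17) with $\sigma=0$ at level $E_0-\frac14g(t-s\tau(t))$. Delay preserves (14), so after a restart at $T$ they belong to $\mathcal D$. Thus (12) holds, and the time average $\bar v$ again satisfies
$$\bar g\le e\le5\bar h,\qquad \bar g\ge(e/10)^{13/12},\qquad e=E_0-\mathcal E(\bar v).$$
Since $q_v$ is Lipschitz, the last term of (4) for this time average is at most $C\tau[\Psi]_+$. Also $\tau\le c\bar g$. So, for small $c$,
$$\|\Lambda_{\bar v}\|_+\le e-\bar g/8 .$$
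The residual is continuous for $\|\cdot\|_+$ on $(t_*,T]$, by Step 2.

*Step 6: restoring momentum.* To pass from $\|\cdot\|_+$ to $\|\cdot\|_*$, solve the following equation in the finite-dimensional space $\mathcal Z$:
$$\dot z=-\Pi\big(\Lambda_{\bar v}-\mathcal B(\bar v+z,\cdot)+\mathcal B(\bar v,\cdot)\big),\qquad z(t_*)=0 .$$
By Step 2, Gronwall's lemma and (20), the solution exists up to $T$ and satisfies
$$\|z(t)\|\le C\int_{t_*}^te\le C\int_{t_*}^th\le C\Big(\frac{g(t-\tau(t))}{K_1}+\tau(t)\Big)\le C\Big(\frac1{K_1}+c\Big)\bar g(t).$$
The constant does not depend on $K_1$, $k_0$ or $c$. By (16), $\bar v+z$ is a subsolution, with
$$\|\Lambda_{\bar v+z}\|_*\le e-\bar g/8+C\|z\| .$$

Put $\tilde e=E_0-\mathcal E(\bar v+z)$, so that $|\tilde e-e|\le C\|z\|$. Choose $K_1$ large and $c$ small. Then
$$e/2\le\tilde e\le2e,\qquad \|\Lambda_{\bar v+z}\|_*\le\tilde e-\bar g/16 .$$
Proposition 6 applies on $(t_*,T)$ with energy $\tilde e$, with $\eta$ a small multiple of $\tilde e^{1/12}$, and with $\kappa$ tending to zero at both endpoints.

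It extends the weak solution $v|_{[0,t_*]}$ to $[0,T]$. The energy equals $E_0$ before $T$, and the vorticity is at most $M+C2^{-k_0/4}$. The final state $\bar v(T)+z(T)$ has vorticity of bounded support and energy $E_0-\tilde e(T)<E_0$. Step 4 completes the proof. ∎
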